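\documentclass[10pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thm2}{Theorem}[section]
\newtheorem{lem2}[thm2]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{cons}[thm]{Construction}
\newtheorem{disc}[thm]{Discussion}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{On Strong Convergence for Direct Products of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We will show that the existence of finite dimensional unitary representations converging strongly to the regular representation does not pass to direct products. Specifically, we will construct a group $\Gamma$ on three generators which has such representations, even with finite images, whereas $\Gamma\times\Gamma$ has none. Thus the exactness assumption in the known theorem on direct products cannot be removed. Along the way, Toeplitz-Pimsner algebras will be used to remove the exactness assumption from the corresponding theorem on free products and representations with finite images.
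\end{abstract}

\section{Introduction}

Since Haagerup and Thorbj{\o}rnsen established it for free groups, strong convergence of finite dimensional representations has become a basic tool in operator algebras and in spectral geometry (see \cite{HT}, \cite{BC}, and the survey \cite{Ma}). It is now available for a large class of groups, and this class is closed under many operations. Several of these permanence results, however, assume that one of the groups involved is exact.

In this paper all groups are countable and discrete, and all representations are unitary and act on non-zero Hilbert spaces. We write $\lambda_G$ for the left regular representation of $G$, $\tau$ for the canonical trace on $C^*_r(G)$, and $\tr$ for the normalized trace of a matrix. A representation is called \emph{finite} if it is finite dimensional and has finite image. A group $G$ is \emph{purely matricial field} (PMF) if it has finite dimensional representations $\pi_n$ such that
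\[
\lim_{n\to\infty}\|\pi_n(z)\|=\|\lambda_G(z)\|
\]
for all $z\in\C[G]$. It is \emph{purely finite field} (PFF) if, in addition, the $\pi_n$ can be chosen finite with $\tr(\pi_n(g))\to0$ for all $g\neq e$. Some authors also include the condition on traces in the definition of PMF; our results hold with either convention. Notice that PFF groups are residually finite. The following theorem collects the known results that concern us.

\begin{thm2}[Due to Bordenave, Collins, Gao, Kunnawalkam Elayavalli, Magee, Manzoor, Patchell, Thomas, and others; see Section 1 and Lemma 2.4 of \cite{GKMP}]
\label{known}
\mbox{}
\begin{enumerate}
\item Finitely generated virtually special groups are PFF. These include finitely generated virtually free groups and, by \cite{Ag}, hyperbolic groups acting geometrically on CAT(0) cube complexes.
\item The properties PMF and PFF pass to subgroups and to finite index overgroups.
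\item If $G$ and $H$ are PMF (respectively PFF) and one of them is exact, then $G\times H$ is PMF (respectively PFF).
\item If $G$ and $H$ are PFF and one of them is exact, then $G\ast H$ is PFF.
\end{enumerate}
\end{thm2}

Whether strong convergence passes to direct products without exactness is recorded as an open problem in the introduction of \cite{GKM} (see also \cite{GKMP}). We will answer it negatively for both PMF and PFF. A related recent theorem of Ozawa \cite{Oz} gives an MF C$^*$-algebra whose tensor product with the hyperfinite II$_1$ factor is infinite. That obstruction cannot occur for reduced group C$^*$-algebras, since they have faithful traces.

We will verify that groups are PFF by means of upper bounds alone. Call a representation of $G$ \emph{tempered} if it is weakly contained in $\lambda_G$. Call a sequence of representations $\pi_n:G\to\mathcal{B}(\mathcal{H}_n)$, of any dimensions, \emph{asymptotically tempered} if
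\[
\limsup_{n\to\infty}\|\pi_n(z)\|\leq\|\lambda_G(z)\|
\]
for all $z\in\C[G]$. Equivalently, the \emph{limit representation}
\[
\pi_\infty:G\to\frac{\prod_{n\geq1}\mathcal{B}(\mathcal{H}_n)}{\bigoplus_{n\geq1}\mathcal{B}(\mathcal{H}_n)}
\]
is tempered, where the quotient is represented faithfully on a Hilbert space. It suffices to test the countably many $z$ with coefficients in $\mathbb{Q}+\mathbb{Q}\sqrt{-1}$, which we call \emph{rational}. This permits diagonal arguments. Finally, homomorphisms $q_n:G\to V_n$ are \emph{eventually faithful} if, for each $g\neq e$, we have $q_n(g)\neq e$ for all large $n$.

\begin{lem2}
\label{basic}
Let $G$ be a group.
\begin{enumerate}
\item If $(\pi_n)_{n\geq1}$ is asymptotically tempered and $\kappa$ is a finite dimensional representation of $G$, then $(\pi_n\otimes\kappa)_{n\geq1}$ is asymptotically tempered.
\item Let $q_n:G\to V_n$ be eventually faithful homomorphisms into PFF groups and let $\theta_n$ be finite representations of $G$. If $(\theta_n\otimes(\lambda_{V_n}\circ q_n))_{n\geq1}$ is asymptotically tempered, then $G$ is PFF.
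\item If $G$ is residually finite and has an asymptotically tempered sequence of finite representations, then $G$ is PFF.
\end{enumerate}
\end{lem2}
\begin{proof}
The limit representation in the first statement is $\pi_\infty\otimes\kappa$, which is tempered by Fell's absorption principle.

For the second statement, fix $n$ and let $(\kappa_{n,m})_{m\geq1}$ be finite representations showing that $V_n$ is PFF. Their limit representation extends to a $^*$-homomorphism on $C^*_r(V_n)$, which is completely contractive. As $\theta_n$ is finite dimensional,
\[
\limsup_{m\to\infty}\|(\theta_n\otimes(\kappa_{n,m}\circ q_n))(z)\|\leq\|(\theta_n\otimes(\lambda_{V_n}\circ q_n))(z)\|
\]
for all $z\in\C[G]$. A diagonal argument now gives integers $m(n)$ such that the finite representations $\pi_n:=\theta_n\otimes(\kappa_{n,m(n)}\circ q_n)$ are asymptotically tempered and $\tr(\pi_n(g))\to0$ for all $g\neq e$. Hence
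\[
\liminf_{n\to\infty}\|\pi_n(z)\|\geq\lim_{n\to\infty}\tr(\pi_n(z^*z)^r)^{\frac{1}{2r}}=\tau((z^*z)^r)^{\frac{1}{2r}}
\]
for all $r\geq1$. The right-hand side increases to $\|\lambda_G(z)\|$ since $\tau$ is faithful.

For the third statement, take eventually faithful homomorphisms $q_n$ onto finite groups $V_n$. The first statement and a diagonal argument provide representations $\theta_n$ as in the second statement.
\end{proof}

Our starting point is the paper \cite{Sk} of Skoufranis. There exactness is characterized as the property that minimal tensor products preserve convergence of norms, and reduced free products are shown to preserve it with no exactness assumption. The reason is that a reduced free product can be recovered from a Toeplitz-Pimsner algebra, which is universal for relations that pass to quotients of direct products by direct sums. In Section 2 we will apply this idea to free products twisted by arbitrary finite dimensional representations. It will follow that the fourth statement of Theorem \ref{known} holds without exactness and that every PFF group embeds into a PFF group on three generators.

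In Section 3 we will prove our main result, Theorem \ref{main}: there is a PFF group $\Gamma$ on three generators such that $\Gamma\times\Gamma$ is not PMF. We will first construct two PFF groups $G$ and $H$ whose finite dimensional representations occur only at widely separated, alternating scales. Given a representation of each, the one at the larger scale will detect that the other is finite dimensional, so $G\times H$ will not be PMF. The results of Section 2 will then place $G$ and $H$ inside one finitely generated PFF group.

In Section 4 we will list some remaining problems. In particular, we do not settle the variant of the direct product problem in which approximate representations are allowed.

\section{Free Products without Exactness}

\subsection{Notation and a Construction}

The goal of this section is the following result.

\begin{thm}
\label{free}
\mbox{}
\begin{enumerate}
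\item The free product of any two PFF groups is PFF.
\item Every PFF group embeds into a PFF group generated by three elements.
\end{enumerate}
\end{thm}

In \cite{GKMP} free products are reached by way of direct products, and Section 3 will show that this route is unavailable in general. We will keep the device from \cite{GKMP} of tensoring with the regular representation of a virtually free quotient. The norms will be estimated with the following algebra from Section 2.3 of \cite{Sk}, in which the two factors appear as direct summands.

\begin{cons}
\label{toeplitz}
Let $G_1$ and $G_2$ be groups, let $\mathfrak{A}_i:=C^*_r(G_i)$, and let
\[
\mathcal{K}:=\bigoplus_{m\geq1}\ \bigoplus_{i_1\neq i_2,\ \ldots,\ i_{m-1}\neq i_m}\ell_2(G_{i_1})\otimes\cdots\otimes\ell_2(G_{i_m}).
\]
Represent $\mathfrak{A}_1\oplus\mathfrak{A}_2$ on $\mathcal{K}$ by letting $A_1\oplus A_2$ act on each summand as $A_{i_1}\otimes I$. Let $S\in\mathcal{B}(\mathcal{K})$ be the isometry which sends a vector $\eta$ in a summand with first index $i$ to $\delta_e\otimes\eta$, where $\delta_e\in\ell_2(G_j)$ and $j\neq i$. Then
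\[
S^*AS=\tau(A)I_{\mathfrak{A}_j}
\]
whenever $A\in\mathfrak{A}_i$ and $j\neq i$. Let $\mathfrak{T}(G_1,G_2):=C^*(\mathfrak{A}_1\oplus\mathfrak{A}_2,S)$. For $A\in\mathfrak{A}_1\cup\mathfrak{A}_2$ define
\[
P:=I-S^2(S^*)^2,\qquad U:=P(S+S^*)P,\qquad\psi(A):=PAP+UAU.
\]
We will identify group elements with their images in reduced group C$^*$-algebras.
\end{cons}

\begin{lem}
\label{facts}
With the notation of Construction \ref{toeplitz}, the following hold.
\begin{enumerate}
\item Let $\Phi:\mathfrak{A}_1\oplus\mathfrak{A}_2\to\mathfrak{D}$ be a unital $^*$-homomorphism and let $T\in\mathfrak{D}$ satisfy $T^*\Phi(A)T=\tau(A)\Phi(I_{\mathfrak{A}_j})$ whenever $A\in\mathfrak{A}_i$ and $j\neq i$. Then $\Phi$ extends to a $^*$-homomorphism on $\mathfrak{T}(G_1,G_2)$ with $\Phi(S)=T$.
\item There are contractive, completely positive maps
\[
C^*_r(G_1\ast G_2)\stackrel{\Psi}{\longrightarrow}\mathfrak{T}(G_1,G_2)\stackrel{\Xi}{\longrightarrow}\mathcal{B}(\ell_2(G_1\ast G_2))
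\]
such that $\Xi\circ\Psi$ is the inclusion, $\Psi(I)=P$, and $\Psi(g_1\cdots g_m)=\psi(g_1)\cdots\psi(g_m)$ for every reduced word $g_1\cdots g_m$.
\end{enumerate}
\end{lem}
\begin{proof}
The algebra $\mathfrak{T}(G_1,G_2)$ is the Toeplitz-Pimsner algebra of the correspondence associated with the unital, completely positive map $A_1\oplus A_2\mapsto\tau(A_2)I\oplus\tau(A_1)I$. The first statement is its universal property (see \cite{Pi} or Section 4.6 of \cite{BO}). The second statement is Theorem 4.8.2 of \cite{BO} in the form given in Lemma 2.4.3 of \cite{Sk}, where $\Xi$ is the compression to a subspace of $\mathcal{K}$.
\end{proof}

\subsection{Limits of Twisted Free Products}

The point of the next result is that nothing is assumed about the relative position of $\theta_n(G_1)$ and $\theta_n(G_2)$. Its proof combines the arguments of Section 2.4 and Lemma 3.5 of \cite{Sk}. Related results for amalgamated free products may be found in \cite{GK}.

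\begin{prop}
\label{twisted}
For $i\in\{1,2\}$ let $q_{i,n}:G_i\to Q_{i,n}$ be eventually faithful homomorphisms, and let $q_n:G_1\ast G_2\to Q_{1,n}\ast Q_{2,n}$ be their free product. Let $\theta_n:G_1\ast G_2\to\mathcal{B}(\mathcal{H}_n)$ be finite dimensional representations. Suppose that
\[
\left(\theta_n|_{G_i}\otimes(\lambda_{Q_{i,n}}\circ q_{i,n})\right)_{n\geq1}
\]
is asymptotically tempered for each $i\in\{1,2\}$. Then $(\theta_n\otimes(\lambda_{Q_{1,n}\ast Q_{2,n}}\circ q_n))_{n\geq1}$ is asymptotically tempered.
\end{prop}
\begin{proof}
Let $\mathfrak{T}_n:=\mathfrak{T}(Q_{1,n},Q_{2,n})$, let $S_n$, $\psi_n$, $\Psi_n$, and $\Xi_n$ be the associated objects, and let
\[
\mathfrak{D}:=\frac{\prod_{n\geq1}(\mathcal{B}(\mathcal{H}_n)\otimes_{\min}\mathfrak{T}_n)}{\bigoplus_{n\geq1}(\mathcal{B}(\mathcal{H}_n)\otimes_{\min}\mathfrak{T}_n)}.
\]
Write $[X_n]$ for the class in $\mathfrak{D}$ of a bounded sequence $(X_n)_{n\geq1}$. By assumption there is a unital $^*$-homomorphism $\Phi:\mathfrak{A}_1\oplus\mathfrak{A}_2\to\mathfrak{D}$ with $\Phi(g)=[\theta_n(g)\otimes q_{i,n}(g)]$ for all $g\in G_i$. Let $T:=[I\otimes S_n]$. If $g\in G_i$ and $j\neq i$ then, by eventual faithfulness,
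\[
T^*\Phi(g)T=\left[\tau(q_{i,n}(g))\,\theta_n(g)\otimes I_{C^*_r(Q_{j,n})}\right]=\tau(g)\Phi(I_{\mathfrak{A}_j}).
\]
This relation extends to $\mathfrak{A}_i$ by linearity and density. Hence Lemma \ref{facts} extends $\Phi$ to $\mathfrak{T}(G_1,G_2)$ with $\Phi(S)=T$.

Since $P$ and $U$ are fixed polynomials in $S$ and $S^*$, we have $\Phi(\psi(g))=[\theta_n(g)\otimes\psi_n(q_{i,n}(g))]$ for all $g\in G_i$. The image under $q_n$ of a given reduced word is reduced for all large $n$. Therefore
\[
\Phi(\Psi(g))=[\theta_n(g)\otimes\Psi_n(q_n(g))]
\]
for all $g\in G_1\ast G_2$, including $g=e$. Let $z=\sum_gz_gg\in\C[G_1\ast G_2]$. By applying the contractions $Id\otimes\Xi_n$, we obtain that
\begin{align*}
\limsup_{n\to\infty}\left\|\sum_gz_g\theta_n(g)\otimes q_n(g)\right\|
&\leq\limsup_{n\to\infty}\left\|\sum_gz_g\theta_n(g)\otimes\Psi_n(q_n(g))\right\|\\
&=\|\Phi(\Psi(z))\|\leq\|\lambda_{G_1\ast G_2}(z)\|.\qedhere
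\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{free}}

\begin{disc}
\label{chain}
Let $G$ be PFF. There are normal subgroups $G=D_0\supseteq D_1\supseteq\cdots$ of finite index with trivial intersection, and finite representations $\sigma_n$ of $G$, such that $\sigma_n$ is trivial on $D_{n+1}$ and $(\sigma_n\otimes\lambda_{G/D_n})_{n\geq1}$ is asymptotically tempered. Indeed, once $D_n$ is chosen, Lemma \ref{basic} provides a finite representation $\sigma_n$ with
\[
\|(\sigma_n\otimes\lambda_{G/D_n})(z)\|\leq\|\lambda_G(z)\|+\frac1n
\]
for the first $n$ rational $z$. We then choose $D_{n+1}\subseteq D_n\cap\ker(\sigma_n)$ omitting the first $n$ non-identity elements of $G$.
\end{disc}

\begin{proof}[Proof of the first statement of Theorem \ref{free}]
Let $G_1$ and $G_2$ be PFF, let $D_{i,n}$ and $\sigma_{i,n}$ be as in Discussion \ref{chain} for $G_i$, and let $Q_{i,n}:=G_i/D_{i,n}$. Let $\theta_n$ be the representation of $G_1\ast G_2$ which is $\sigma_{1,n}\otimes I$ on $G_1$ and $I\otimes\sigma_{2,n}$ on $G_2$. Then $\theta_n$ is finite and its restriction to $G_i$ is a multiple of $\sigma_{i,n}$. Thus Proposition \ref{twisted} applies. The groups $Q_{1,n}\ast Q_{2,n}$ are virtually free and the maps $q_n$ are eventually faithful, so $G_1\ast G_2$ is PFF by Lemma \ref{basic}.
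\end{proof}

The second statement is an analog of the embedding theorems of Higman, Neumann, and Neumann \cite{HNN} for countable groups and of Wilson \cite{Wi} for residually finite groups.

\begin{proof}[Proof of the second statement of Theorem \ref{free}]
Let $G$, $D_n$, and $\sigma_n$ be as in Discussion \ref{chain}. First we claim that $G$ is generated by a sequence $(g_j)_{j\geq0}$ such that each $D_n$ contains all but finitely many terms. To see this, let $T_n\subseteq D_n$ be a set of representatives for $D_n/D_{n+1}$, list the elements of $G$ as $h_0,h_1,\ldots$, and write $h_n=t_0\cdots t_{n-1}h'_n$ with $t_j\in T_j$ and $h'_n\in D_n$. Listing the finite sets $T_n\cup\{h'_n\}$ one after another proves the claim.

Define $f:\Z\to G$ by $f(0)=e$ and $f(2^jm)=g_j$ for odd $m$. Then $f(\Z)$ generates $G$, and $f$ is periodic modulo each $D_n$. Choose a period $p_n$ of $f$ modulo $D_n$ so that $p_n\to\infty$.

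Let $\F_\infty$ be the free group on $\{x_i\}_{i\in\Z}$ and let $E:=G\ast\F_\infty$. Let the free group $\F_2$ on $\{\alpha,\beta\}$ act on $E$ by automorphisms which fix $G$ pointwise and satisfy
\[
\alpha(x_i)=x_{i+1}\qquad\mbox{and}\qquad\beta(x_i)=f(i)x_i.
\]
Let $\Gamma:=E\rtimes\F_2$. Since $x_i=\alpha^ix_0\alpha^{-i}$ and $f(i)=\beta x_i\beta^{-1}x_i^{-1}$ in $\Gamma$, the elements $x_0$, $\alpha$, and $\beta$ generate $\Gamma$. It remains to show that $\Gamma$ is PFF.

Let $E_n:=(G/D_n)\ast\F_{p_n}$, viewed as the quotient of $E$ in which the indices of the $x_i$ are read modulo $p_n$. Then $\alpha$ and $\beta$ descend to automorphisms of $E_n$. These fix $G/D_n$ pointwise and permute the finite set $\{gx_i\mid g\in G/D_n,\ i\in\Z/p_n\Z\}$, so they generate a finite group $\Delta_n$. Hence $V_n:=E_n\rtimes\Delta_n$ is finitely generated and virtually free. Let $q_n:\Gamma\to V_n$ be the natural homomorphism.

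Next we will extend a multiple of $\sigma_n$ to $\Gamma$. Let $\Omega_n$ be the set of homomorphisms $\omega:E\to G/D_{n+1}$ which factor through $E_{n+1}$ and restrict to the quotient map on $G$. This set is finite, non-empty, and invariant under precomposition with the action of $\F_2$. View $\sigma_n$ as a representation of $G/D_{n+1}$ on $\mathcal{H}_n$. For $y\in E$ and $\gamma\in\F_2$ define operators on $\ell_2(\Omega_n)\otimes\mathcal{H}_n$ by
\[
\theta_n(y)(\delta_\omega\otimes\xi):=\delta_\omega\otimes\sigma_n(\omega(y))\xi\qquad\mbox{and}\qquad\theta_n(\gamma)(\delta_\omega\otimes\xi):=\delta_{\omega\circ\gamma^{-1}}\otimes\xi.
\]
Then $\theta_n(\gamma)\theta_n(y)\theta_n(\gamma)^{-1}=\theta_n(\gamma(y))$, so $\theta_n$ is a representation of $\Gamma$. Its image consists of block permutation matrices with non-zero blocks in $\sigma_n(G)$ and thus is finite. Its restriction to $G$ is a multiple of $\sigma_n$.

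We claim that Proposition \ref{twisted} applies to $\theta_n|_E$ and the maps $E\to E_n$. The assumptions on the factor $G$ hold by Discussion \ref{chain}. For the factor $\F_\infty$, notice that $\langle x_{-m},\ldots,x_m\rangle$ maps injectively into $\F_{p_n}$ as soon as $p_n>2m$. On this subgroup the representation in question is then a multiple of the regular representation by Fell's absorption principle. This proves the claim. Since $\lambda_{V_n}|_{E_n}$ is a multiple of $\lambda_{E_n}$, the limit representation $\pi_\infty$ of
\[
\pi_n:=\theta_n\otimes(\lambda_{V_n}\circ q_n)
\]
has tempered restriction to $E$.

Finally, let $r:\Gamma\to\F_2$ be the quotient map. As $C^*_r(\F_2)$ is exact, the fifth statement of Theorem 1.1 of \cite{Sk} gives
\[
\limsup_{n\to\infty}\|(\pi_n\otimes(\lambda_{\F_2}\circ r))(z)\|=\|(\pi_\infty\otimes(\lambda_{\F_2}\circ r))(z)\|
\]
for all $z\in\C[\Gamma]$. The representation on the right is induced from $\pi_\infty|_E$ and hence is tempered. The homomorphisms $(q_n,r):\Gamma\to V_n\times\F_2$ are eventually faithful, and $V_n\times\F_2$ is PFF by Theorem \ref{known}. Therefore $\Gamma$ is PFF by Lemma \ref{basic}.
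\end{proof}

\section{Direct Products}

\subsection{Notation and the Main Result}

We now turn to direct products, for which we will prove the following.

\begin{thm}
\label{main}
For every $\epsilon>0$ there exist a PFF group $\Gamma$ generated by three elements and an element $z\in\C[\Gamma\times\Gamma]$ such that
\[
\|\lambda_{\Gamma\times\Gamma}(z)\|\leq\epsilon\qquad\mbox{and}\qquad\|\pi(z)\|\geq1
\]
for every finite dimensional representation $\pi$ of $\Gamma\times\Gamma$. In particular, neither PMF nor PFF is preserved by direct products of finitely generated groups.
\end{thm}

\begin{nota}
Fix an integer $d\geq2$ with $12/d\leq\epsilon$. Let $\F_d$ be the free group on $a_1,\ldots,a_d$, which we view as a subgroup of the commutator subgroup of $\F_2$. For $k\geq1$ let $N_k$ be the intersection of all subgroups of $\F_d$ of index at most $k$. Then $N_1=\F_d$, each $N_k$ is normal in $\F_d$ with $k\leq[\F_d:N_k]<\infty$, and every finite index subgroup of $\F_d$ contains $N_k$ for all large $k$. If $\sigma$ and $\rho$ are representations of $G$ and $H$, then $\sigma\boxtimes\rho$ denotes the representation $(g,h)\mapsto\sigma(g)\otimes\rho(h)$ of $G\times H$.
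\end{nota}

In Section 3.2 we will build a group containing Schreier graphs that cover every finite quotient of $\F_d$. In Section 3.3 we will add lamps to obtain a group $L$ in which fixed elements of the group algebra move along these graphs. In Section 3.4 we will enlarge groups so as to create gaps among their representations. In Section 3.5 these gaps will be interleaved to complete the proof.

\subsection{A Non-Exact Group}

A graph is labelled by a finite set $\Sigma$ if each directed edge carries an element of $\Sigma^{\pm}:=\Sigma\cup\Sigma^{-1}$ and opposite edges carry inverse labels. For labelled graphs $\Theta_k$, the group $\langle\Sigma\mid\Theta_1,\Theta_2,\ldots\rangle$ is the quotient of the free group on $\Sigma$ by the labels of all closed paths. The $\Z/2\Z$-homology cover of a connected graph $\Theta$ is the cover corresponding to the kernel of $\pi_1(\Theta)\to H_1(\Theta;\Z/2\Z)$.

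\begin{thm}[Osajda]
\label{osajda}
There exist a finite set $\Sigma$ and finite, connected, simple, $2d$-regular graphs $(\Theta_k)_{k\geq1}$ labelled by $\Sigma$ with the following property. For each $k$ let $\overline{\Theta}_k$ be a finite, connected, normal cover of $\Theta_k$, and let $\widehat{\Theta}_k$ be the $\Z/2\Z$-homology cover of $\overline{\Theta}_k$ with the induced labelling. Then
\begin{enumerate}
\item each group $M_k:=\langle\Sigma\mid\widehat{\Theta}_1,\ldots,\widehat{\Theta}_k\rangle$ is hyperbolic and acts geometrically on a CAT(0) cube complex, and
\item each $\widehat{\Theta}_k$ embeds as a labelled graph into the Cayley graph of $M:=\langle\Sigma\mid\widehat{\Theta}_1,\widehat{\Theta}_2,\ldots\rangle$.
\end{enumerate}
\end{thm}
\begin{proof}
See Lemma 2.1, Lemma 2.3, and Section 3 of \cite{Os2}. The labelling comes from \cite{Os1}. It has the property that a reduced path in $\Theta_k$ of length at least $\frac{1}{24}$ of the girth shares its label with no other such path. The required small cancellation conditions are deduced from this in \cite{Os2} using only that the covers are finite and normal.
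\end{proof}

By Petersen's $2$-factor theorem, the edges of $\Theta_k$ can be oriented and coloured by $a_1,\ldots,a_d$ so that each vertex has one incoming and one outgoing edge of each colour. Fix such colourings and lift them to all covers. A path now has both a label and a colour word, the latter lying in $\F_d$.

In \cite{Os2} the covers are chosen so that finite quotients of $M_k$ survive in $M$. We will use the same method to preserve representations.

\begin{lem}
\label{monster}
The covers in Theorem \ref{osajda} can be chosen so that the colour word of every closed path in $\widehat{\Theta}_k$ lies in $N_k$, and so that the direct power $M^m$ is PFF for every $m\geq1$.
\end{lem}
\begin{proof}
Let $F$ be the free group on $\Sigma$ and view $F^m\subseteq F^{m+1}$ in the first $m$ coordinates. List the rational elements of $\bigcup_{m\geq1}\C[F^m]$ as $y_1,y_2,\ldots$ with $y_j\in\C[F^j]$. We use the same symbols for their images in quotient groups. We will recursively choose covers $\overline{\Theta}_k$ and finite index normal subgroups $R_k$ of $F$.

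Suppose these have been chosen for all indices less than $k$. Reading colours and labels defines a homomorphism
\[
\pi_1(\Theta_k)\to(\F_d/N_k)\times\prod_{j<k}(F/R_j).
\]
Let $\overline{\Theta}_k$ be the cover corresponding to its kernel. Then every closed path in $\widehat{\Theta}_k$ has its colour word in $N_k$ and its label in $R_j$ for all $j<k$.

The group $M_k$ is now determined. It is PFF by Theorem \ref{known}, and it is exact as it is hyperbolic (see Section 5.3 of \cite{BO}). Hence $M_k^k$ is PFF. Choose a finite representation $\kappa_k$ of $M_k^k$ and an integer $r_k$ such that
\[
\|\kappa_k(y_j)\|\leq\tau_{M_k^k}\left((y_j^*y_j)^{r_k}\right)^{\frac{1}{2r_k}}+\frac1k\qquad(*)
\]
for all $j\leq k$. Let $B_k\subseteq F$ be the finite set consisting of the words of length at most $k$ and the coordinates of the elements in the supports of $(y_j^*y_j)^{r_k}\in\C[F^k]$ for $j\leq k$. As $M_k$ is residually finite and $\kappa_k$ is finite, we may choose a finite index normal subgroup $R_k\supseteq\ker(F\to M_k)$ such that $\kappa_k$ is trivial on $R_k^k$ and every element of $B_k\cap R_k$ is trivial in $M_k$. This completes the recursion.

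By construction,
\[
\ker(F\to M_k)\subseteq\ker(F\to M)\subseteq R_k
\]
for all $k$. Thus $\kappa_k$ is a representation of $M^k$, and an element of $B_k$ is trivial in one of $M_k$, $M$, and $F/R_k$ if and only if it is trivial in all three. It follows that $M$ is residually finite and that the traces in $(*)$ are unchanged when $M_k$ is replaced with $M$. Hence $\|\kappa_k(y_j)\|\leq\|\lambda_{M^k}(y_j)\|+\frac1k$ for all $j\leq k$. Therefore $(\kappa_k|_{M^m})_{k\geq m}$ is asymptotically tempered for each $m$, and Lemma \ref{basic} completes the proof.
\end{proof}

\subsection{Detecting Finite Quotients}

The use of lamps to make elements of a group algebra follow prescribed subgraphs of a Cayley graph is familiar from work on the Atiyah problem (see \cite{DS} and \cite{Au}). We will apply it to the graphs $\widehat{\Theta}_k$.

\begin{cons}
\label{lamps}
Fix $M$ as in Lemma \ref{monster} and let $X_k\subseteq M$ be the vertex set of an embedded copy of $\widehat{\Theta}_k$. The colouring defines a transitive right action of $\F_d$ on $X_k$ whose stabilizers lie in $N_k$. For $x\in X_k$ let $s_i(x)\in\Sigma^\pm$ be the label of the outgoing edge of colour $a_i$. Thus $x\cdot a_i=xs_i(x)$, where the product on the right is taken in $M$.

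Let $\mathcal{I}:=(\Sigma^\pm)^d\times(\Sigma^\pm)^d\times\{0,1\}$ and write its elements as $t=(t_1,\ldots,t_d,t'_1,\ldots,t'_d,t_0)$. Choose a finite elementary abelian $2$-group $C$ with distinct characters $\{\chi_t\}_{t\in\mathcal{I}}$, and let $e_t\in\C[C]$ be the corresponding pairwise orthogonal projections. Define
\[
L:=\F_2\times(C\wr M),
\]
where $C\wr M=(\bigoplus_MC)\rtimes M$ and $C$ is identified with the summand at the identity. Notice that $\F_d\subseteq[L,L]$. Let
\[
A_k:=\bigoplus_{x\in X_k}xCx^{-1}\subseteq L.
\]
This is an elementary abelian $2$-group with $|A_k|\geq2^k$, since $|X_k|\geq[\F_d:N_k]\geq k$.

For $i\in\{1,\ldots,d\}$ and $s\in\Sigma^\pm$ define elements of $\C[L]$ by
\[
p_{i,s}:=\sum_{t\,:\,t_i=s}e_t,\qquad p'_{i,s}:=\sum_{t\,:\,t'_i=s}e_t,\qquad v_i:=\sum_{s\in\Sigma^\pm}p'_{i,s}\,s^{-1}\,p_{i,s}.
\]
Finally, define elements of $\C[L\times L]=\C[L]\otimes\C[L]$ by
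\[
z_0:=\frac1d\sum_{i=1}^da_i^{-1}\otimes1,\qquad z_1:=\frac1d\sum_{i=1}^da_i^{-1}\otimes v_i,\qquad z_2:=\frac1d\sum_{i=1}^dv_i\otimes a_i^{-1}.
\]
\end{cons}

\begin{lem}
\label{powers}
Every group containing a finite direct power of $L$ as a subgroup of finite index is PFF.
\end{lem}
\begin{proof}
As $C$ is finite abelian and $M$ is residually finite, $C\wr M$ is residually finite by \cite{Gr}. The quotient map $(C\wr M)^m\to M^m$ has abelian kernel, so it pulls $\lambda_{M^m}$ back to a tempered representation. Consequently it pulls asymptotically tempered sequences back to asymptotically tempered sequences. Thus $(C\wr M)^m$ is PFF by Lemma \ref{monster} and Lemma \ref{basic}. Since $\F_2^m$ is exact and PFF, the result follows from Theorem \ref{known}.
\end{proof}

\begin{lem}
\label{small}
For each $j\in\{0,1,2\}$ we have $\|\lambda_{L\times L}(z_j)\|\leq2/\sqrt d$.
\end{lem}
\begin{proof}
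For fixed $i$, each of $\{p_{i,s}\}_s$ and $\{p'_{i,s}\}_s$ is a family of pairwise orthogonal projections. Hence $v_i$ is a contraction in every representation of $L$. Since $\lambda_L|_{\F_d}$ is a multiple of $\lambda:=\lambda_{\F_d}$, it suffices to recall the inequality
\[
\left\|\sum_{i=1}^d\lambda(a_i^{-1})\otimes T_i\right\|\leq2\sqrt d
\]
for contractions $T_i$ (see \cite{HP}). To prove it, let $P_i^{\pm}$ be the projection onto the span of the reduced words beginning with $a_i^{\pm1}$. Then $\lambda(a_i^{-1})=P_i^-\lambda(a_i^{-1})+\lambda(a_i^{-1})P_i^+$. This splits the operator into a sum of $d$ contractions with orthogonal ranges and a sum of $d$ contractions with orthogonal supports. Each sum has norm at most $\sqrt d$.
\end{proof}

\begin{defn}
A representation of a group containing $L$ is \emph{$k$-full} if its restriction to $A_k$ contains all but at most one of the characters of $A_k$. A $k$-full representation has dimension at least $2^k-1$.
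\end{defn}

\begin{lem}
\label{large}
Let $\sigma$ and $\rho$ be representations of $L$. If $\sigma$ is trivial on $N_k$ and $\rho$ is $k$-full, then
\[
\|(\sigma\boxtimes\rho)(z_1)\|=\|(\rho\boxtimes\sigma)(z_2)\|\geq1.
\]
\end{lem}
\begin{proof}
The two operators are unitarily equivalent. For $o,x\in X_k$ let
\[
t(o,x):=\left(s_1(x),\ldots,s_d(x),s_1(x\cdot a_1^{-1}),\ldots,s_d(x\cdot a_d^{-1}),\delta_{o,x}\right)\in\mathcal{I}.
\]
Each $o\in X_k$ determines the character of $A_k$ given by $xcx^{-1}\mapsto\chi_{t(o,x)}(c)$. Different vertices $o$ give different characters and $|X_k|\geq2$, so one of these characters occurs in $\rho$. Fix such an $o$ and a corresponding unit eigenvector $\xi$.

For $x\in X_k$ let $\xi_x:=\rho(x^{-1})\xi$. Then $\rho(e_{t(o,x)})\xi_x=\xi_x$. In particular $\xi_x\perp\xi_o$ whenever $x\neq o$. Moreover, if $s=s_i(x)$ then
\[
\rho(v_i)\xi_x=\rho(p'_{i,s})\rho(s^{-1}x^{-1})\xi=\rho(p'_{i,s})\xi_{x\cdot a_i}=\xi_{x\cdot a_i}.
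\]

Let $\eta$ be a unit vector in the space of $\sigma$. For $w\in\F_d$ define $\eta_{o\cdot w}:=\sigma(w^{-1})\eta$. This is well-defined as the stabilizer of $o$ lies in $N_k$, and it satisfies $\sigma(a_i^{-1})\eta_x=\eta_{x\cdot a_i}$. Since $a_i$ permutes $X_k$, the vector
\[
\zeta:=\sum_{x\in X_k}\eta_x\otimes\xi_x
\]
is fixed by each $\sigma(a_i^{-1})\otimes\rho(v_i)$ and thus by $(\sigma\boxtimes\rho)(z_1)$. Finally $\langle\zeta,\eta_o\otimes\xi_o\rangle=1$, so $\zeta\neq0$.
\end{proof}

\subsection{Another Embedding}

The group $L\times L$ is PFF, so it has representations to which Lemma \ref{large} does not apply. The next lemma will let us pass to larger groups to which these representations do not extend, while retaining a finite quotient of our choice.

\begin{lem}
\label{gap}
Let $K$ be a residually finite group, let $A\subseteq K$ be a non-trivial finite elementary abelian $2$-group, and let $q:K\to Q$ be a homomorphism into a finite group. There is a group $K'\supseteq K$ such that
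\begin{enumerate}
\item $K'$ has a finite index subgroup isomorphic to a finite direct power of $K$,
\item $q$ extends to a homomorphism $q':K'\to Q$, and
\item for every representation $\rho$ of $K'$, either $\rho$ is trivial on $[K,K]\cap\ker(q)$ or $\rho|_A$ contains all but at most one of the characters of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a finite quotient $\overline K$ of $K$ into which $A$ injects, and let $Y:=\overline K\times\{1,\ldots,6\}$. Each $g\in K$ acts on $Y$ by left translation in the first coordinate. The resulting permutation $\overline g$ is even, being six copies of a single permutation. Let
\[
W:=K^Y\rtimes\Alt(Y)
\]
and let $c_g\in K^Y$ be the constant function with value $g$. Constant functions commute with $\Alt(Y)$, so $\iota(g):=c_g\overline g$ defines an injective homomorphism $\iota:K\to W$. Let $K':=Q\times W$ and identify $g\in K$ with $(q(g),\iota(g))$. The first statement is clear, and the second holds with $q'$ the projection onto $Q$.

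Since $A$ acts freely on $Y$ with an even number of orbits, we may write $Y=A\times J$, where $|J|$ is even and $\overline a(b,j)=(ab,j)$. Define $\varphi\in K^Y$ by $\varphi(b,j)=b$. Then $\overline a\varphi^{-1}\overline a^{-1}$ is the function $(b,j)\mapsto b^{-1}a$, so
\[
\varphi\,\overline a\,\varphi^{-1}=c_a\overline a=\iota(a)
\]
for all $a\in A$. For $\gamma\in\mathrm{Aut}(A)$ the permutation $u_\gamma(b,j):=(\gamma(b),j)$ is even and conjugates $\overline a$ to $\overline{\gamma(a)}$. Hence $w_\gamma:=\varphi u_\gamma\varphi^{-1}\in W$ satisfies $w_\gamma\iota(a)w_\gamma^{-1}=\iota(\gamma(a))$ for all $a\in A$.

Let $\rho$ be a representation of $K'$, and view $Q$ and $W$ as commuting subgroups of $K'$. Suppose first that $\rho$ is trivial on $\iota(A)\subseteq W$. Then $\ker(\rho)$ contains $\overline a$ for all $a\in A$, and thus contains the simple group $\Alt(Y)$. Therefore $\rho$ agrees on all the coordinate copies of $K$ in $K^Y$. Distinct copies commute, so $\rho(W)$ is abelian. An element $g\in[K,K]\cap\ker(q)$ is identified with $\iota(g)\in[W,W]$, whence $\rho(g)=I$.

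Suppose instead that $\rho$ is non-trivial on $\iota(A)$. By decomposing $\rho$ over the finite abelian group $q(A)\times\iota(A)$, we find a unit vector $\xi$ and characters $\chi_0$ and $\chi\neq1$ of $A$ such that
\[
\rho(q(a))\xi=\chi_0(a)\xi\qquad\mbox{and}\qquad\rho(\iota(a))\xi=\chi(a)\xi
\]
for all $a\in A$. As $w_\gamma$ commutes with $Q$, the vector $\rho(w_\gamma^{-1})\xi$ is an eigenvector for $A\subseteq K'$ with character $\chi_0\cdot(\chi\circ\gamma)$. The automorphism group of an elementary abelian $2$-group acts transitively on its non-trivial characters. Thus every character of $A$ other than $\chi_0$ occurs in $\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{cons}
\label{tower}
We will define groups $K_n\supseteq L$ with $K_n\subseteq K_{n+2}$, homomorphisms $q_n:K_n\to Q_n$ into finite groups, and integers $k_n\geq n$ with $N_{k_n}\subseteq\ker(q_n)$. Each $K_n$ will have a finite index subgroup isomorphic to a finite direct power of $L$, and thus will be PFF by Lemma \ref{powers}. Whenever a group $K_n$ is defined, we fix enumerations of $K_n\setminus\{e\}$ and of the rational elements of $\C[K_n]$.

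Let $K_0=K_1=L$, let $Q_0$ and $Q_1$ be trivial, and let $k_0=k_1=1$. Suppose the objects with indices at most $n+1$ have been defined. Apply Lemma \ref{gap} to the group $K_n$, the subgroup $A_{k_{n+1}}$, and the homomorphism $q_n$. This gives a group $K_{n+2}\supseteq K_n$ and an extension $q'_n:K_{n+2}\to Q_n$. Since $N_{k_n}\subseteq[L,L]\cap\ker(q_n)$,
\[
\mbox{every representation of }K_{n+2}\mbox{ is either trivial on }N_{k_n}\mbox{ or }k_{n+1}\mbox{-full.}\qquad(**)
\]
As $K_{n+2}$ is PFF, it has a finite representation $\pi_{n+2}$ such that, for each $m\leq n+2$ with $m\equiv n\pmod 2$,
\[
\|\pi_{n+2}(y)\|\leq\|\lambda_{K_m}(y)\|+\frac{1}{n+2}
\]
for the first $n$ rational $y\in\C[K_m]$, and $\pi_{n+2}(g)\neq I$ for the first $n$ elements $g\in K_m\setminus\{e\}$. Let
\[
Q_{n+2}:=Q_n\times\pi_{n+2}(K_{n+2})\qquad\mbox{and}\qquad q_{n+2}:=(q'_n,\pi_{n+2}).
\]
Finally, choose $k_{n+2}\geq n+2$ with $N_{k_{n+2}}\subseteq\ker(q_{n+2})$. This completes the recursion. Define
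\[
G:=\bigcup_{n\geq0}K_{2n}\qquad\mbox{and}\qquad H:=\bigcup_{n\geq0}K_{2n+1}.
\]
\end{cons}

\begin{lem}
\label{GH}
The groups $G$ and $H$ are PFF.
\end{lem}
\begin{proof}
Fix an even $n\geq2$. For $j\geq0$ compose $q_{n+2j}$ with the coordinate projection $Q_{n+2j}\to Q_n$. Each of these homomorphisms extends the previous one, so together they extend $q_n$ to a homomorphism $G\to Q_n$. Hence $\pi_n$ extends to a finite representation of $G$. Reduced norms are unchanged on passing to a larger group. Therefore these extensions form an asymptotically tempered sequence, and they separate the points of $G$. Thus $G$ is PFF by Lemma \ref{basic}. The same argument with odd indices applies to $H$.
\end{proof}

\begin{lem}
\label{obstruction}
Let $z:=z_0^*z_0+z_1^*z_1+z_2^*z_2\in\C[L\times L]\subseteq\C[G\times H]$. Then $\|\lambda_{G\times H}(z)\|\leq\epsilon$, and $\|\pi(z)\|\geq1$ for every finite dimensional representation $\pi$ of $G\times H$.
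\end{lem}
\begin{proof}
Lemma \ref{small} gives $\|\lambda_{G\times H}(z)\|\leq12/d\leq\epsilon$. For the second claim it suffices to show that $\|\pi(z_j)\|\geq1$ for some $j$. By passing to an irreducible subrepresentation, we may assume that $\pi=\sigma\boxtimes\rho$ for finite dimensional representations $\sigma$ of $G$ and $\rho$ of $H$.

Let $\sigma_n:=\sigma$ for even $n$ and $\sigma_n:=\rho$ for odd $n$, so that $\sigma_n$ is defined on $K_{n+2}$. For large $n$ the dimension of $\sigma_n$ is less than $2^{k_{n+1}}-1$. For such $n$ the representation $\sigma_n$ is not $k_{n+1}$-full, and hence is trivial on $N_{k_n}$ by $(**)$. Let $n\geq0$ be the least integer such that $\sigma_n$ is trivial on $N_{k_n}$.

If $n=0$ then $\sigma$ is trivial on $N_1=\F_d$, so $\pi(z_0)=I$. If $n\geq1$ then $\sigma_{n-1}$ is not trivial on $N_{k_{n-1}}$, so $\sigma_{n-1}$ is $k_n$-full by $(**)$. Lemma \ref{large} now gives $\|\pi(z_1)\|\geq1$ when $n$ is even and $\|\pi(z_2)\|\geq1$ when $n$ is odd.
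\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{GH} and Theorem \ref{free}, the group $G\ast H$ is PFF and embeds into a PFF group $\Gamma$ generated by three elements. Then $G\times H\subseteq\Gamma\times\Gamma$. Let $z$ be as in Lemma \ref{obstruction}. We have $\|\lambda_{\Gamma\times\Gamma}(z)\|=\|\lambda_{G\times H}(z)\|\leq\epsilon$. Every finite dimensional representation $\pi$ of $\Gamma\times\Gamma$ restricts to one of $G\times H$, so $\|\pi(z)\|\geq1$.
\end{proof}

In Corollary 1.3 of \cite{GKMP} it is shown that graph products of exact PFF groups are PFF. We can now say for which graphs exactness is needed.

\begin{cor}
Let $\mathcal{G}$ be a finite simple graph. Every graph product of PFF groups over $\mathcal{G}$ is PFF if and only if $\mathcal{G}$ has no edges.
\end{cor}
\begin{proof}
If there are no edges then the graph product is a free product, and Theorem \ref{free} applies. Otherwise the graph product of copies of the group $\Gamma$ from Theorem \ref{main} contains $\Gamma\times\Gamma$.
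\end{proof}

The construction also separates true representations from approximate ones. Recall that a group is \emph{MF} if its reduced C$^*$-algebra embeds into $\prod_{n\geq1}\mathcal{M}_{m_n}(\C)/\bigoplus_{n\geq1}\mathcal{M}_{m_n}(\C)$ for some integers $m_n$.

\begin{cor}
\label{local}
There is a residually finite MF group which is not PMF, although all of its finitely generated subgroups are PFF.
\end{cor}
\begin{proof}
Take $G\times H$ with $\epsilon<1$. It is residually finite by Lemma \ref{GH} and is not PMF by Lemma \ref{obstruction}. It is the increasing union of the groups $K_{2n}\times K_{2n+1}$, which are PFF by Lemma \ref{powers}. By a diagonal argument, choose a finite representation of each of these subgroups so that the norm of every element of $\C[G\times H]$ converges to its reduced norm. Each group element lies in the domain of all but finitely many of these representations, so they define the required embedding.
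\end{proof}

\section{Open Questions}

We close with three problems that the above arguments leave unanswered.

\medskip
\noindent{\bf Question 1)} \textit{Is the direct product of two MF groups MF?}
\medskip

By Corollary \ref{local}, the pair $G$, $H$ is not a counterexample. The proof of Lemma \ref{obstruction} needs $(**)$ for all $n$, whereas an approximate representation is required to respect only finitely many relations.

\medskip
\noindent{\bf Question 2)} \textit{Can the group $\Gamma$ in Theorem \ref{main} be finitely presented?}
\medskip

By Theorem \ref{known}, such a group would be finitely presented, residually finite, and non-exact. The groups obtained from Theorem \ref{osajda} are defined by infinitely many relations, and Theorem \ref{free} controls only the number of generators.

\medskip
\noindent{\bf Question 3)} \textit{If $K\times K'$ is PMF for every PMF group $K'$, must $K$ be exact?}
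\medskip

A positive answer would be a group-theoretic counterpart of Theorem 1.1 of \cite{Sk}. The difficulty is that Construction \ref{tower} creates gaps among the representations of both factors, while here one factor is given in advance.

\section{Acknowledgments and References}

Besides the sources credited above, two earlier ideas influenced Section 3. Pairing a family of unitaries with a matching family in a second tensor factor to produce a fixed vector is a standard way to exploit non-exactness (see \cite{JP}). Ruling out PMF by finding a fixed vector in every finite dimensional representation is the strategy used for $\mathrm{SL}_4(\Z)$ in \cite{MS}. Numbered references to \cite{Sk}, \cite{Os2}, and \cite{GKMP} are to the arXiv versions.

\begingroup
\renewcommand{\section}[2]{}
\endgroup

\end{document}
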